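\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Rn}{\mathbb{R}^n}
\newcommand*{\Sn}{\mathbb{S}^{n-1}}
\newcommand*{\al}{\alpha_\lambda}
\newcommand*{\W}{\mathcal{W}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\divg}{\operatorname{div}}
\newcommand*{\supp}{\operatorname{supp}}
\newcommand*{\ip}[2]{\langle #1,#2\rangle}

\title[Classification of positive $p$-eigenfunctions]{Classification of the positive eigenfunctions of the $p$-Laplacian in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all positive solutions of $\Delta_p v=\lambda v^{p-1}$ in $\Rn$, for $1<p<\infty$ and $\lambda>0$, with no assumption at infinity. A boundary trace of $v^{p(p-1)/2}$ puts them in order preserving bijection with the non-zero finite positive measures on the sphere. This gives a nonlinear Martin representation and a sharp form of the symmetry theorem of Dutta and Thizy.
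\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is the set of all positive weak solutions $v\in W^{1,p}_{\rm loc}(\Rn)$ of
\begin{equation}\label{eq}
-\Delta_p v=-\lambda v^{p-1}\quad\text{in }\Rn,
\end{equation}
where $n\ge2$, $1<p<\infty$ and $\lambda>0$. Such solutions are of class $C^1$ by \cite{DiB}, \cite{Tol}. We write
\[
\al:=\Big(\frac{\lambda}{p-1}\Big)^{1/p},\qquad \kappa:=\frac{p(p-1)}2,\qquad m:=\frac{n-1}{2}.
\]
The simplest solutions are the exponentials $e^{\al\ip x\xi}$ with $\xi\in\Sn$. Dutta and Thizy \cite[Theorem 1.1]{DT} proved for $1<p<n$ that a solution satisfying
\begin{equation}\label{DTbound}
C_1e^{\al\ip x\xi}\le v(x)\le C_2e^{\al\ip x\xi}\quad\text{in }\Rn,\qquad C_1,C_2>0,
\end{equation}
is a multiple of $e^{\al\ip x\xi}$. For $p=2$ much more is true. The positive solutions are exactly the functions
\begin{equation}\label{linear}
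v(x)=\int_{\Sn}e^{\al\ip x\xi}\,d\mu(\xi),
\end{equation}
and the positive measure $\mu$ is unique (see \cite{CL}). The lack of such a representation for $p\ne2$ is pointed out in \cite{DT}. We obtain its counterpart for every $p$.

\subsection{The eigenfunction equation in $\Rn$}
Let $\mathcal S$ be the set of positive solutions of \eqref{eq}, with the topology of $C^1_{\rm loc}(\Rn)$. Let $\mathcal M$ be the set of non-zero finite positive Borel measures on $\Sn$, with the topology of weak convergence. To a non-negative continuous function $v$ defined near infinity we associate the measures
\begin{equation}\label{trace}
d\mu_{v,r}(\theta):=\Big(\frac{\kappa\al r}{2\pi}\Big)^{m}\big(e^{-\al r}v(r\theta)\big)^{\kappa}\,d\theta ,
\end{equation}
where $d\theta$ is the surface measure of $\Sn$. If they converge weakly as $r\to\infty$, we call the limit $\mu_v$ the \emph{trace} of $v$. By Laplace's method the trace of $Ce^{\al\ip x\xi}$ is $C^\kappa\delta_\xi$. Our main result is the following.

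\begin{theorem}\label{main}
Let $n\ge2$, $1<p<\infty$ and $\lambda>0$.
\begin{enumerate}[\rm(i)]
\item Every $v\in\mathcal S$ is log-convex and has a trace $\mu_v\in\mathcal M$.
\item There is $C=C(n,p)$ such that for all $v\in\mathcal S$ and $x\in\Rn$,
\begin{equation}\label{rep}
C^{-1}v(x)\le\Big(\int_{\Sn}e^{\kappa\al\ip x\xi}\,d\mu_v(\xi)\Big)^{1/\kappa}\le C\,v(x).
\end{equation}
\item For $v_1,v_2\in\mathcal S$, we have $v_1\le v_2$ in $\Rn$ if and only if $\mu_{v_1}\le\mu_{v_2}$.
\item Every $\mu\in\mathcal M$ is the trace of exactly one solution $v_\mu\in\mathcal S$, and $v\mapsto\mu_v$ is a homeomorphism from $\mathcal S$ onto $\mathcal M$.
\end{enumerate}
\end{theorem}

For $p=2$ we have $\kappa=1$, and $v_\mu$ is given by \eqref{linear}. For $p\neq2$ one cannot take $C=1$ in \eqref{rep}, and no other positive exponent can replace $\kappa$; see Remark~\ref{sharp}.

To our knowledge, the closest earlier results for $p\neq2$ are the theorem of \cite{DT} and its predecessor in hyperbolic space \cite{DS}. Both characterize a single solution, up to a factor, through point-wise bounds. The number $m/\kappa=\frac{n-1}{p(p-1)}$ already occurs in the decay estimates of He and Xiang \cite{HX}. For a different quasi-linear equation, that of travelling graphs of the forced mean curvature flow, Monneau, Roquejoffre and Roussier-Michon \cite{MRR} used logarithms of integrals like the one in \eqref{rep} as barriers. They constructed solutions at bounded distance from these barriers for special classes of measures. Measures also parametrize entire solutions of the Fisher--KPP equation; see \cite{HN} and the recent work \cite{GWZ}.

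Our first application concerns the symmetry problem of \cite{DT}. The restriction $p<n$ and the lower bound in \eqref{DTbound} can be dropped. The upper bound is needed only along one ray, and only up to a factor $e^{o(|x|)}$.

\begin{corollary}\label{liouville}
Let $v\in\mathcal S$. Then
\begin{equation}\label{rate}
h_v(\theta):=\lim_{t\to+\infty}\frac{\log v(t\theta)}{t}=\al\max_{\eta\in\supp\mu_v}\ip\theta\eta\quad\text{for all }\theta\in\Sn .
\end{equation}
For $\xi\in\Sn$ the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $v(x)=Ce^{\al\ip x\xi}$ for some $C>0$;
\item $h_v(-\xi)\le-\al$;
\item $h_v(\theta)<\al$ for every $\theta\ne\xi$.
\end{enumerate}
\end{corollary}

These conditions are sharp. Indeed, take the solution with trace $\delta_\xi+\delta_\eta$, where $\eta\ne\xi$ is close to $\xi$. It satisfies the lower bound in \eqref{DTbound}, it violates (c) only at $\theta=\eta$, and $h_v(-\xi)=-\al\ip\xi\eta$ is as close to $-\al$ as we wish.

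The second application identifies the minimal Martin boundary of \eqref{eq} with $\Sn$. It also shows that \eqref{rep} becomes exact at infinity in every direction of $\supp\mu_v$. As usual, $v\in\mathcal S$ is called \emph{minimal} if every $u\in\mathcal S$ with $u\le v$ is a multiple of $v$.

\begin{corollary}\label{martin}
The minimal solutions are exactly the functions $Ce^{\al\ip x\xi}$ with $C>0$ and $\xi\in\Sn$. Moreover, for every $v\in\mathcal S$ and every $\xi\in\supp\mu_v$,
\begin{equation}\label{fatou}
\Big(\int_{\Sn}e^{\kappa\al t\ip\xi\eta}\,d\mu_v(\eta)\Big)^{-1/\kappa}v(x+t\xi)\longrightarrow e^{\al\ip x\xi}
\end{equation}
in $C^1_{\rm loc}(\Rn)$ as $t\to+\infty$. In particular $\nabla\log v(t\xi)\to\al\xi$.
\end{corollary}

\subsection{The eigenfunction equation in exterior domains}
Finite energy solutions outside a ball are studied in \cite[Corollary 1.3]{DT}. Theorem~\ref{main} allows us to describe the exterior solutions with no condition at infinity. We put $v_0:=0$.

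\begin{theorem}\label{exterior}
Let $n\ge2$, $1<p<\infty$ and $\lambda>0$. Let $\Omega\subset\Rn$ be a smooth domain with non-empty compact complement, and let $f\in C(\partial\Omega)$ be positive. Then every positive solution $u\in C(\overline\Omega)\cap W^{1,p}_{\rm loc}(\Omega)$ of
\begin{equation}\label{ext}
-\Delta_pu=-\lambda u^{p-1}\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega
\end{equation}
has a trace. Each $\mu\in\mathcal M\cup\{0\}$ is the trace of exactly one such solution $u$, and $u-v_\mu$ is bounded in $\Omega$.
\end{theorem}

\section{Main ideas and preparation for the proof of Theorem~\ref{main}}
Replacing $v$ by $v(\cdot/\al)$, we assume from now on that $\lambda=p-1$, so that $\al=1$. Then $v$ solves \eqref{eq} if and only if $w=\log v$ is a weak solution of
\begin{equation}\label{eqw}
\Delta_pw=H(\nabla w),\qquad H(\eta):=(p-1)(1-|\eta|^p).
\end{equation}
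Let $\W:=\{\log v:v\in\mathcal S\}$ and $\W_0:=\{w\in\W:w(0)=0\}$. The set $\W$ is invariant under translations and under addition of constants.

The exponent $\kappa$ is suggested by a formal computation, similar to the one behind the barriers of \cite{MRR}. Suppose that $|\nabla w|$ is close to $1$ and that the second derivative of $w$ in the direction of $\nabla w$ is negligible. Then \eqref{eqw} is close to $\Delta w=\kappa(1-|\nabla w|^2)$, which is the linear equation $\Delta U=\kappa^2U$ for $U=v^\kappa$. In the proof this observation takes the form of an almost conserved flux. The errors are controlled by the convexity of $w$, which we establish in this section.

We use the following standard facts.
\begin{enumerate}[(F1)]
\item Non-negative solutions of $\Delta_pv=\lambda v^{p-1}$ satisfy the Harnack inequality \cite{Ser}, \cite{Tru} and interior $C^{1,\gamma}$ estimates \cite{DiB}, \cite{Tol}. In particular $\W_0$ is compact in $C^1_{\rm loc}(\Rn)$.
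\item Let $v_1$ be a subsolution and $v_2$ a supersolution of this equation in a bounded open set, both continuous up to the boundary. If $v_1\le v_2$ on the boundary, then $v_1\le v_2$ inside (test with $(v_1-v_2-\eps)_+$). In a smooth bounded domain, the Dirichlet problem with positive continuous data has a unique solution, and it is positive. (Use minimization, boundary regularity \cite{Lie} and approximation of the data; for positivity compare with $\eps e^{x_1}$.) Taking logarithms gives the corresponding statements for \eqref{eqw}.
\item A solution $w$ of \eqref{eqw} is smooth near each point where $\nabla w\ne0$. There its directional derivatives solve a linear uniformly elliptic equation with bounded coefficients and no zeroth order term. So does the difference of two solutions, near a point where they have the same non-zero gradient. The strong maximum principle \cite[Theorem 3.5]{GT} applies in both cases.
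\end{enumerate}

The first lemma is \cite[Lemma 2.1]{DT} when $p<n$, where it is adapted from Sung and Wang \cite{SW}. A short proof for all $p$ is given in the Appendix.

\begin{lemma}\label{grad}
Every $w\in\W$ satisfies $|\nabla w|\le1$ in $\Rn$.
\end{lemma}

In the opposite direction, solutions must grow at almost this rate. Put $p':=\frac p{p-1}$, $a:=\frac n{p-1}$ and
\[
b(r):=\int_0^r\Big(\frac t{t+a}\Big)^{\frac1{p-1}}dt .
\]
There are constants $c,C>0$ depending on $n,p$ such that
\begin{equation}\label{b}
b(r)\ge c\,r^{p'}\ \text{ for }0\le r\le1,\qquad b(r)\ge r-C\log(1+r)\ \text{ for }r\ge0 .
\end{equation}

\begin{lemma}\label{growth}
If $w$ solves \eqref{eqw} in a neighborhood of $\overline{B_r(z)}$, then
\[
\max_{\partial B_r(z)}w\ge w(z)+b(r).
\]
\end{lemma}
\begin{proof}
The $C^1$ function $B(x):=b(|x|)$ satisfies weakly
\[
\Delta_pB=\divg\frac{x}{|x|+a}\le\frac n{|x|+a}=(p-1)(1-|\nabla B|^{p-1})\le H(\nabla B).
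\]
By (F2), $w\le B(\cdot-z)-b(r)+\max_{\partial B_r(z)}w$ in $B_r(z)$. Now evaluate at $z$.
\end{proof}

The main obstacle to maximum principle arguments is the degeneracy of $\Delta_p$ at critical points. We avoid these points with a penalization that is flatter than $|\zeta|^{p'}$. Such test functions are familiar from the viscosity theory of the $p$-Laplacian \cite{JLM}. For $\tau>0$ let
\[
P_\tau(\zeta):=\tau\,|\zeta/\tau|^{p'+1},\qquad\zeta\in\Rn.
\]
This function is of class $C^2$, and
\begin{equation}\label{P}
|\zeta|-P_\tau(\zeta)\le\tau,\qquad |\zeta|-P_\tau(\zeta)\to-\infty\ \text{ as }|\zeta|\to\infty.
\end{equation}

\begin{lemma}\label{touch}
For each $\tau>0$ there is $\delta=\delta(n,p,\tau)>0$ with the following property. If $w\in\W$ and $w-P_\tau(\cdot-z_0)$ attains its global maximum at $z=z_0+\zeta$, then $|\zeta|\le\tau$ and $|\nabla w(z)|\ge\delta$.
\end{lemma}
\begin{proof}
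We have $\nabla w(z)=\nabla P_\tau(\zeta)$, a vector of length $(p'+1)|\zeta/\tau|^{p'}$. Hence $|\zeta|\le\tau$ by Lemma~\ref{grad}. By \eqref{b} we can fix $r=r(n,p,\tau)>0$ with $b(r)>\tau(r/\tau)^{p'+1}$. Lemma~\ref{growth} and maximality give
\[
b(r)\le\max_{|h|=r}w(z+h)-w(z)\le\max_{|h|=r}P_\tau(\zeta+h)-P_\tau(\zeta).
\]
The right side tends to $\tau(r/\tau)^{p'+1}$ as $\zeta\to0$. So $|\zeta|$ is bounded below by a positive constant depending only on $n,p,\tau$, and the same follows for $|\nabla w(z)|$.
\end{proof}

We can now prove convexity. The method is the tripling of variables of Ishii and Lions \cite{IL}, which is related to Korevaar's concavity maximum principle \cite{Kor}.

\begin{lemma}\label{convex}
Every $w\in\W$ is convex.
\end{lemma}
\begin{proof}
We first bound the possible failure of convexity. Let $w\in\W$, $z,h\in\Rn$ and $R:=1+|h|^2$. By Lemma~\ref{growth} there is $\xi\in\Sn$ with $w(z+R\xi)\ge w(z)+b(R)$. By Lemma~\ref{grad}, $w(z\pm h)\ge w(z)+b(R)-|R\xi\mp h|$. Since
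\[
|R\xi-h|+|R\xi+h|\le2\sqrt{R^2+|h|^2}\le2R+1,
\]
we deduce from \eqref{b} that
\begin{equation}\label{log}
2w(z)-w(z+h)-w(z-h)\le C(n,p)\log(2+|h|).
\end{equation}

Suppose that some element of $\W$ is not convex. Then the left side of \eqref{log} takes a positive value, which we call $4\tau$. For $\eps>0$, $w\in\W$ and $x,y,z\in\Rn$, set $\zeta:=z-\frac{x+y}2$ and
\[
\Psi_\eps(w,x,y,z):=2w(z)-w(x)-w(y)-2P_\tau(\zeta)-\eps|x-y|.
\]
For small $\eps$ we have $\sup\Psi_\eps\ge3\tau$. By Lemma~\ref{grad} and \eqref{log},
\begin{equation}\label{coercive}
\Psi_\eps\le2\big(|\zeta|-P_\tau(\zeta)\big)+\min\big\{|x-y|,\,C\log(2+|x-y|)\big\}-\eps|x-y|.
\end{equation}
In computing the supremum we may assume $z=0$ and $w\in\W_0$. By \eqref{P}, \eqref{coercive} and the compactness of $\W_0$, it is attained at some $(w,x,y,z)$. The same inequalities give $|x-y|\ge\tau$ at this point.

Put $e:=\frac{x-y}{|x-y|}$ and $\eta:=\nabla P_\tau(\zeta)$. The first order conditions are
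\[
\nabla w(z)=\eta,\qquad\nabla w(x)=\eta-\eps e,\qquad\nabla w(y)=\eta+\eps e .
\]
By Lemma~\ref{touch}, $|\zeta|\le\tau$ and $|\eta|\ge\delta$, with $\delta$ independent of $\eps$. For $\eps<\delta/2$ the segment $[\eta-\eps e,\eta+\eps e]$ therefore lies in the annulus $\mathcal A:=\{\delta/2\le|\cdot|\le1\}$, and $w$ is smooth near $x,y,z$.

For $\nu\ne0$ let $\sigma(\nu)$ be the positive square root of the matrix
\[
|\nu|^{p-2}\big(\mathrm{Id}+(p-2)|\nu|^{-2}\nu\otimes\nu\big).
\]
It depends smoothly on $\nu$. Away from critical points, \eqref{eqw} reads
\[
\sum_{i=1}^n\ip{\nabla^2w\,\sigma(\nabla w)e_i}{\sigma(\nabla w)e_i}=H(\nabla w).
\]
Write $\sigma_0:=\sigma(\eta)$ and $\sigma_\pm:=\sigma(\eta\pm\eps e)$. For each $i$, the function
\[
t\mapsto\Psi_\eps(w,\,x+t\sigma_-e_i,\,y+t\sigma_+e_i,\,z+t\sigma_0e_i)
\]
has non-positive second derivative at $t=0$. Summing over $i$ gives, in Hilbert--Schmidt norms,
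\[
2H(\eta)-H(\eta-\eps e)-H(\eta+\eps e)\le2|\nabla^2P_\tau(\zeta)|\,\Big|\sigma_0-\frac{\sigma_++\sigma_-}2\Big|^2+\frac{\eps\,|\sigma_+-\sigma_-|^2}{|x-y|}.
\]
The Hessian of $H$ is uniformly negative definite on $\mathcal A$, so the left side is at least $c\eps^2$. The right side is at most $C(\eps^4+\eps^3)$. The constants $c,C>0$ depend only on $n,p,\tau$, so this is a contradiction for small $\eps$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Log-convexity is Lemma~\ref{convex}. For $w\in\W$ we write $\mu_r[w]$ and $\mu[w]$ in place of $\mu_{e^w,r}$ and $\mu_{e^w}$. Adding a constant $t$ to $w$ multiplies these measures by $e^{\kappa t}$. The rest of the proof has five steps. In the first three, constants depend only on $n,p$ unless otherwise indicated.

\medskip\noindent\textbf{Step I: Existence of the trace.}
Let $w\in\W_0$. For $x=r\theta$ with $r>0$ and $\theta\in\Sn$, set
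\[
D:=r-w,\qquad q:=|\nabla w|,\qquad s:=1-\ip{\nabla w}\theta,\qquad Y:=|\nabla w|^{p-2}\nabla w,
\]
with $Y=0$ at critical points. Convexity gives $0=w(0)\ge w(x)-\ip{\nabla w(x)}x$. Together with Lemma~\ref{grad}, this yields
\begin{equation}\label{s}
0\le D\le2r,\qquad0\le1-q\le s\le\frac Dr,\qquad|\nabla w-\theta|^2\le2s.
\end{equation}
Introduce the weight $\rho:=r^{-m}e^{-\kappa D}$, for which $\nabla\rho=\rho\,\big(\kappa(\nabla w-\theta)-\frac mr\theta\big)$. We have $\divg Y=\frac{2\kappa}p(1-q^p)$ and $\divg\theta=\frac{2m}r$. Hence, in the sense of distributions in $\Rn\setminus\{0\}$,
\begin{equation}\label{flux}
\divg\big(\rho\,(Y+\theta)\big)=\rho E,
\end{equation}
where
\[
E:=\kappa\Big[1-s-\ip Y\theta-\frac{p-2}p(1-q^p)\Big]+\frac mr\big(1-\ip Y\theta\big).
\]
We claim that
\begin{equation}\label{errors}
|1-\ip Y\theta|\le Cs,\qquad|Y-\theta|\le C\sqrt s,\qquad|E|\le C\Big(s^2+\frac sr\Big).
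\end{equation}
If $s\ge\frac12$, this follows from $|Y|\le1$ and $s\le 2$. If $s<\frac12$, then $\frac12<q\le1$ and $\ip Y\theta=q^{p-2}(1-s)$, so the first two bounds follow from \eqref{s}. The square bracket in $E$ is then
\[
\Big[(1-q^{p-2})-\frac{p-2}p(1-q^p)\Big]-s\,(1-q^{p-2}).
\]
The first term vanishes at $q=1$ together with its derivative in $q$. This cancellation is the reason for the choice of $\kappa$. Both terms are therefore $O(s^2)$, which proves \eqref{errors}.

Let $\phi\in C^1(\Sn)$, extended to be homogeneous of degree $0$, and define
\[
M_\phi(r):=\int_{\partial B_r}\rho\,\phi=\Big(\frac{2\pi}\kappa\Big)^m\int_{\Sn}\phi\,d\mu_r[w],\qquad F_\phi(r):=\int_{\partial B_r}\rho\,\phi\,\big(1+\ip Y\theta\big).
\]
We next show that
\begin{equation}\label{moment}
\int_{\partial B_r}\rho\,(1+D)^2\le C(\log r)^2M_1(r)\quad\text{for }r\ge2 .
\end{equation}
By Lemma~\ref{growth} and \eqref{b}, $D\le C\log r$ at some point of $\partial B_r$. Since $D$ is $2$-Lipschitz, integration over a cap of radius $1$ gives $\int_{\partial B_r}e^{-\kappa D}\ge cr^{-N}$ for some $N=N(n,p)$. Take $K:=(N+n+1)/\kappa$. As $D\le2r$,
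\[
\int_{\partial B_r\cap\{D>K\log r\}}(1+D)^2e^{-\kappa D}\le Cr^{n+1-\kappa K}\le C\int_{\partial B_r}e^{-\kappa D}.
\]
On the rest of the sphere $(1+D)^2\le C(\log r)^2$, and \eqref{moment} follows.

The vector field in \eqref{flux} and its divergence are continuous, so the divergence theorem holds on annuli. Since $\ip\theta{\nabla\phi}=0$, it gives
\[
F_\phi'(r)=\int_{\partial B_r}\rho\,\big(E\phi+\ip{Y-\theta}{\nabla\phi}\big).
\]
Write $\|\phi\|:=\|\phi\|_{C^1(\Sn)}$, so that $|\nabla\phi|\le\|\phi\|/r$. From \eqref{s}, \eqref{errors} and \eqref{moment} we obtain, for $r\ge2$,
\begin{equation}\label{ode}
|F_\phi-2M_\phi|\le C\|\phi\|\frac{(\log r)^2}{r}M_1,\qquad|F_\phi'|\le C\|\phi\|\frac{(\log r)^2}{r^{3/2}}M_1 .
\end{equation}

First take $\phi=1$. There is $r_*=r_*(n,p)\geq 2$ such that $M_1\le F_1\le3M_1$ for $r\ge r_*$. In this range $|(\log F_1)'|\le Cr^{-3/2}(\log r)^2$, which is integrable. Moreover $M_1(r_*)$ lies between two positive constants, because $0\le D\le2r_*$ on $\partial B_{r_*}$. Hence
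\begin{equation}\label{mass}
C^{-1}\le M_1(r)\le C\quad\text{for all }r\ge r_*,\ w\in\W_0 .
\end{equation}
Now \eqref{ode} shows that, for each $\phi\in C^1(\Sn)$, $M_\phi(r)$ converges as $r\to\infty$, uniformly with respect to $w\in\W_0$. By \eqref{mass} and density the same holds for each $\phi\in C(\Sn)$. Thus the trace exists, and
\begin{equation}\label{mass2}
C^{-1}e^{\kappa w(0)}\le\mu[w](\Sn)\le Ce^{\kappa w(0)}\quad\text{for all }w\in\W .
\end{equation}
This proves (i). For fixed $r$, $M_\phi(r)$ depends continuously on $w$. The uniform convergence therefore also shows that $w\mapsto\mu[w]$ is continuous on $\W_0$, and hence on $\W$.

\medskip\noindent\textbf{Step II: The two-sided estimate.}
We claim that for $w\in\W$ and $y\in\Rn$,
\begin{equation}\label{cov}
d\mu[w(\cdot+y)](\theta)=e^{\kappa\ip y\theta}\,d\mu[w](\theta).
\end{equation}
We may assume $w\in\W_0$. At $x=r\theta$, convexity gives
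\[
e^{\kappa w(x+y)}\ge e^{\kappa w(x)}e^{\kappa\ip y{\nabla w(x)}}\ge e^{\kappa w(x)}\big(e^{\kappa\ip y\theta}-C_y|\nabla w(x)-\theta|\big).
\]
By \eqref{s}, \eqref{moment} and \eqref{mass}, $\int_{\partial B_r}\rho\,|\nabla w-\theta|\le Cr^{-1/2}(\log r)^2\to0$. Letting $r\to\infty$, we obtain the inequality $\ge$ in \eqref{cov}. Applying this inequality to $w(\cdot+y)$ and $-y$ gives the reverse one. Assertion (ii) is now \eqref{mass2} for the function $w(\cdot+y)$.

\medskip\noindent\textbf{Step III: Comparison.}
It is clear from \eqref{trace} that ordered solutions have ordered traces. For the converse we use translations and the strong maximum principle, as in \cite{DT}, together with Lemma~\ref{touch}. Let
\[
\mathcal P:=\{(w_1,w_2)\in\W\times\W:\ \mu[w_1]\le\mu[w_2]\}.
\]
This set is closed by Step I. It is invariant under addition of a common constant and, by \eqref{cov}, under common translations. By (ii), $w_1-w_2\le C$ in $\Rn$ for all $(w_1,w_2)\in\mathcal P$. Fix $\tau>0$ and put
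\[
S_\tau:=\sup\big\{w_1(z)-w_2(x)-P_\tau(z-x):\ (w_1,w_2)\in\mathcal P,\ x,z\in\Rn\big\}\ge0 .
\]
In this supremum we may assume $x=0$ and $w_2\in\W_0$. The expression is then at most $w_1(0)+|z|-P_\tau(z)$, and $w_1(0)\le C$. By \eqref{P}, $S_\tau$ is finite, and $z$ and $w_1(0)$ stay bounded along a maximizing sequence. By (F1), the supremum is attained by some $(w_1,w_2)\in\mathcal P$ at $x=0$ and some $z=\zeta$.

Consider the closed non-empty set
\[
Z:=\{x\in\Rn:\ w_1(x+\zeta)-w_2(x)=S_\tau+P_\tau(\zeta)\}.
\]
For each $x\in Z$, the points $x$ and $z=x+\zeta$ again realize $S_\tau$. Therefore
\begin{equation}\label{contact}
\nabla w_1(x+\zeta)=\nabla w_2(x)=\nabla P_\tau(\zeta)=:\xi\quad\text{for all }x\in Z,
\end{equation}
and $\xi\ne0$ by Lemma~\ref{touch}. The function $w_1(\cdot+\zeta)-w_2$ attains its maximum on $Z$, so $Z$ is open by (F3). Hence $Z=\Rn$.

By \eqref{contact} we now have $w_j(x)=\ip x\xi+a_j$ for $j=1,2$, and $|\xi|=1$ by \eqref{eqw}. The traces are $e^{\kappa a_j}\delta_\xi$, so $a_1\le a_2$. Consequently
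\[
S_\tau=a_1-a_2+\ip\zeta\xi-P_\tau(\zeta)\le\tau .
\]
Taking $z=x$ in the definition of $S_\tau$, we find that every pair in $\mathcal P$ satisfies $w_1\le w_2+\tau$. Letting $\tau\to0$ proves (iii). In particular a solution is determined by its trace.

\medskip\noindent\textbf{Step IV: Traces with a smooth positive density.}
The solution of \eqref{eqw} in $B_R$ with constant boundary data is radial, by uniqueness. Subtract its value at the origin and let $R\to\infty$ along a subsequence. By (F1) we obtain a radial $w_*\in\W_0$, and \eqref{mass} shows that
\begin{equation}\label{radial}
w_*(x)=r-\frac m\kappa\log r+O(1)\quad\text{for }r=|x|\ge1 .
\end{equation}
Let $g\in C^\infty(\Sn)$ and $W(r\theta):=r-\frac m\kappa\log r+g(\theta)$. Fix $A>0$ such that $|W-w_*|\le A/2$ for $r\ge1$. For a large $r_1$ to be chosen, define on $\{r\ge r_1\}$
\[
W_\pm:=W\pm\psi,\qquad\psi:=A\,(r_1/r)^{1/2}\in(0,A].
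\]
In the following expansions the constants depend on $n,p,g,A$, but not on $r_1$:
\begin{gather*}
\nabla W_\pm=\theta+O(r^{-1}),\qquad|\nabla W_\pm|=1-\frac m{\kappa r}\mp\frac\psi{2r}+O(r^{-2}),\\
\nabla^2W_\pm=\frac{\mathrm{Id}-\theta\otimes\theta}r+O(r^{-2}).
\end{gather*}
It follows that
\[
\Delta_pW_\pm=\frac{2m}r+O(r^{-2}),\qquad H(\nabla W_\pm)=\frac{2m}r\pm\frac{\kappa\psi}r+O(r^{-2}).
\]
Since $\psi/r\ge Ar_1r^{-2}$, we can fix $r_1$ so large that $W_+$ is a supersolution and $W_-$ is a subsolution of \eqref{eqw} in $\{r>r_1\}$.

For $R>r_1$ let $w_R$ solve \eqref{eqw} in $B_R$ with $w_R=W$ on $\partial B_R$. By (F2), $|w_R-w_*|\le A/2$ in $B_R$. Thus $W_-\le w_R\le W_+$ on $\partial B_{r_1}\cup\partial B_R$, and by (F2) also in the annulus between these spheres. Along a subsequence $R\to\infty$, $w_R$ converges to some $w\in\W$ with $|w-W|\le\psi$ for $r\ge r_1$. As $\psi\to0$ at infinity,
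\[
d\mu[w]=\Big(\frac\kappa{2\pi}\Big)^me^{\kappa g(\theta)}\,d\theta .
\]
So every measure with a smooth positive density is a trace.

\medskip\noindent\textbf{Step V: Conclusion.}
Suppose that $w_k\in\W$ and $\mu[w_k]\to\mu\in\mathcal M$. By \eqref{mass2} the sequence $w_k(0)$ is bounded, so $(w_k)$ is relatively compact in $\W$. By continuity of the trace, each limit point has trace $\mu$. By Step III there is only one limit point, and the whole sequence converges to it. Measures with smooth positive densities are dense in $\mathcal M$, so Step IV shows that every $\mu\in\mathcal M$ is a trace. Since $\mathcal M$ is metrizable, the same argument proves that the inverse map is continuous. This gives (iv).
\end{proof}

\begin{remark}\label{sharp}
If \eqref{rep} held with $C=1$, then the choice $\mu=\delta_{e_1}+\delta_{-e_1}$ would make $w=\kappa^{-1}\log(2\cosh\kappa x_1)$ a solution of \eqref{eqw}. For $p\ne2$ this is false: as $x_1\to0$, $\Delta_pw$ tends to $0$ or $+\infty$, while $H(\nabla w)\to p-1$.

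Next, suppose that $e^{kw_*}$ is comparable to $\int e^{k\ip x\xi}d\mu(\xi)$ for some $k>0$ and $\mu\in\mathcal M$. Averaging over rotations shows that $e^{kw_*}$ is comparable to $r^{-m}e^{kr}$ at infinity. By \eqref{radial}, $k=\kappa$.
\end{remark}

We turn to the applications, keeping the normalization $\al=1$.

\begin{proof}[Proof of Corollary~\ref{liouville}]
Formula \eqref{rate} follows from \eqref{rep}, since the $L^t(\mu_v)$ norm of $\eta\mapsto e^{\kappa\ip\theta\eta}$ tends to its maximum on $\supp\mu_v$ as $t\to\infty$. By \eqref{rate}, each of (b) and (c) is equivalent to $\supp\mu_v=\{\xi\}$. By Theorem~\ref{main}(iv), so is (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{martin}]
Recall that $\mu_{cv}=c^\kappa\mu_v$ for $c>0$. By Theorem~\ref{main}(iii) and (iv), $v$ is minimal exactly when every measure in $\mathcal M$ below $\mu_v$ is a multiple of $\mu_v$. This means that $\mu_v$ is a multiple of a Dirac mass.

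By \eqref{cov}, the trace of the left side of \eqref{fatou} is the probability measure proportional to $e^{\kappa t\ip\xi\eta}d\mu_v(\eta)$. If $\xi\in\supp\mu_v$, this measure tends to $\delta_\xi$ as $t\to+\infty$. Now \eqref{fatou} follows from Theorem~\ref{main}(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exterior}]
Choose $r_0$ with $K:=\Rn\setminus\Omega\subset B_{r_0}$. We use repeatedly that a non-negative solution plus a positive constant is a supersolution.

\medskip\noindent\textbf{Step I: Existence of the trace.}
Let $u$ be a positive solution of \eqref{ext}. Fix $T>2r_0$ with $e^{b(T)}\ge2$. For $R>r_0+T$, let $V_R$ solve the equation in $B_R$ with $V_R=u$ on $\partial B_R$, and put $a_R:=\max_KV_R$. By (F2),
\[
u-\max f\le V_R\le u+a_R\quad\text{in }\Omega\cap B_R .
\]
Apply Lemma~\ref{growth} to $\log V_R$, with radius $T$, at a point of $K$ where $V_R=a_R$. This gives $x$ with $r_0<|x|<r_0+T$ and $2a_R\le V_R(x)\le u(x)+a_R$. Hence $a_R$ is bounded independently of $R$. By (F1), a subsequence of $V_R$ converges to some $v\in\mathcal S\cup\{0\}$, and $u-v$ is bounded.

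For every $\eps>0$ we then have $|u^\kappa-v^\kappa|\le\eps v^\kappa+C_\eps$. It follows from \eqref{trace} that $u$ has a trace $\mu$ equal to that of $v$. Thus $v=v_\mu$.

\medskip\noindent\textbf{Step II: Existence of solutions.}
Given $\mu\in\mathcal M\cup\{0\}$, let $u_R$ solve the equation in $\Omega\cap B_R$, with data $f$ on $\partial\Omega$ and $v_\mu+1$ on $\partial B_R$. By (F2), $|u_R-v_\mu|$ is bounded independently of $R$, so a subsequence converges in $C^1_{\rm loc}(\Omega)$. Again by (F2),
\[
\sup_{\Omega\cap B_{r_0}}|u_R-u_{R'}|\le\max_{\partial B_{r_0}}|u_R-u_{R'}|,
\]
so the convergence is uniform near $\partial\Omega$. The limit $u$ solves \eqref{ext} and is positive by the Harnack inequality. Its trace is $\mu$, because $u-v_\mu$ is bounded.

\medskip\noindent\textbf{Step III: Uniqueness.}
Let $u_1,u_2$ be positive solutions of \eqref{ext} with the same trace. By Step I, $u_1-u_2$ is bounded. For $\eps>0$ put $\tilde u:=(1+\eps)u_2$ and $h:=(u_1-\tilde u-\eps)_+$. The function $h$ vanishes near $\partial\Omega$. On $\{h>0\}$ we have $\eps u_2\le u_1-u_2$, so $u_1$ and $\tilde u$ are bounded there. By (F1) their gradients are bounded there too. In addition, $u_1^{p-1}-\tilde u^{p-1}\ge c_\eps>0$ on this set.

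We may therefore test the difference of the equations for $u_1$ and $\tilde u$ with $he^{-t|x|}$, where $t>0$. The monotonicity of $\eta\mapsto|\eta|^{p-2}\eta$ gives
\[
\lambda c_\eps\int_\Omega he^{-t|x|}\,dx\le C_\eps\,t\int_\Omega he^{-t|x|}\,dx<\infty,
\]
with $C_\eps$ independent of $t$. For small $t$ this forces $h\equiv0$. Letting $\eps\to0$ gives $u_1\le u_2$, and by symmetry $u_1=u_2$.
\end{proof}

\section{Appendix}
\subsection{The sharp gradient estimate for all $p$}
The argument below uses the translation method from the proof of \cite[Theorem 1.1]{DT}.

\begin{proof}[Proof of Lemma~\ref{grad}]
By (F1), $L:=\max_{w\in\W_0}|\nabla w(0)|$ is finite and attained. We have $L\ge1$, because the function $x\mapsto x_1$ belongs to $\W_0$. By translation invariance, $|\nabla w|\le L$ in $\Rn$ for all $w\in\W$.

Take a maximizer $w$ and write $\nabla w(0)=Le$ with $e\in\Sn$. Then $\partial_ew\le L$ in $\Rn$. The set $\{\partial_ew=L\}$ is closed, non-empty and free of critical points, so it is open by (F3). Hence $\partial_ew\equiv L$, which together with $|\nabla w|\le L$ gives $\nabla w\equiv Le$. Now \eqref{eqw} yields $H(Le)=0$, that is, $L=1$.
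\end{proof}

\end{document}
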